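\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\dE{\mathsf E}
\newcommand\dH{\mathsf H}
\newcommand\dI{\mathsf I}
\newcommand\dX{\mathsf X}
\newcommand\dY{\mathsf Y}

\title{Chromatic roots of the infinite triangular lattice pinch the real axis at four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the largest real point on the limiting curve of chromatic roots of the two-dimensional triangular lattice is 4, and that Baxter's formula for the chromatic polynomial of this lattice holds in a complex neighbourhood of $(4,\infty)$.
\end{abstract}

\section{Introduction}

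Birkhoff \cite{Bi} introduced the chromatic polynomial $P(G,q)$ in 1912 as an analytic approach to the 4-colour problem. Birkhoff and Lewis \cite{BL} proved that planar graphs have no chromatic roots in $[5,\infty)$, and conjectured the same for $[4,\infty)$. Narrow strips of the triangular lattice show that 4 cannot be improved. Beraha and Kahane \cite{BK} used cylinders of circumference four to obtain complex roots tending to 4, and Royle \cite{Ro} obtained {\em real} roots tending to 4 by attaching suitable graphs to the ends of these cylinders. More recently, Perrett and Thomassen \cite{PT} showed that planar chromatic roots are dense in almost all of $(3,4)$, and Mactabi \cite{Ma} has announced triangulations with real roots near each Beraha number.

In all of these results the graph is chosen to suit the root. Statistical mechanics asks instead where the roots of the lattice itself go when {\em both} of its dimensions are large, since the real points at which they accumulate are the phase transitions of the zero-temperature Potts antiferromagnet. Baxter \cite{Ba1,Ba2} used the Bethe ansatz to predict that the roots of the triangular lattice fill out a curve that surrounds the segment $[0,4]$ and meets the real axis for the last time at $q_c=4$. His argument assumes that he has identified the dominant eigenvalue of a transfer matrix. For non-integer $q$ this matrix has no evident positivity, and Jacobsen, Salas and Sokal \cite{JSS}, who computed the curves for widths up to 12, treat both the solution and the value $q_c=4$ as conjectures.

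In this paper we prove that $q_c=4$. Every neighbourhood of 4 contains a {\em positive proportion} of the chromatic roots of all sufficiently wide and long cylinders, whatever planar graphs are attached to their ends (Theorem~\ref{thm:four}). Near every real $q>4$, including the interval $(4,5)$, Baxter's eigenvalue is simple and dominant, with a gap that is uniform in the width (Theorem~\ref{thm:dom}). For large tori that are long enough relative to their width, there are no roots there at all (Theorem~\ref{thm:torus}).

\section{Triangular lattice graphs}

The cylinder $m_P\times n_F$ has vertex set $\mathbb Z_m\times\{1,\dots,n\}$, with $(i,j)$ adjacent to $(i+1,j)$, $(i,j+1)$ and $(i+1,j+1)$. Reading $j$ modulo $n$ gives the torus $m_P\times n_P$. An {\em end-graph} of width $m$ is a loopless plane graph with a distinguished face bounded by an $m$-cycle. As in \cite{Ro}, $X_{A,B}(n)$ is the result of gluing end-graphs $A$ and $B$ to the two boundary cycles of $m_P\times n_F$. The bare cylinder is the case $A=B=C_m$.

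By the theorem of Beraha, Kahane and Weiss \cite{BKW}, the roots of $m_P\times n_F$ accumulate, as $n\to\infty$, on a union of arcs $\cB_m$ and at finitely many other points, each of which attracts a bounded number of roots. Let $\cB_\infty$ be the set of limit points of the $\cB_m$ as $m\to\infty$. Following \cite{JSS}, we define $q_c$ to be the largest real point of $\cB_\infty$.

Throughout, we write
$$q=2-x-1/x,\qquad r=|x|<1 .$$
This identifies the punctured unit disc with $\mathbb C\setminus[0,4]$, and the interval $(-1,0)$ with $(4,\infty)$. Baxter's prediction for the growth rate per vertex outside the curve is
$$
g(q)=-\frac1x\prod_{j\ge1}\frac{(1-x^{6j-3})(1-x^{6j-2})^2(1-x^{6j-1})}{(1-x^{6j-5})(1-x^{6j-4})(1-x^{6j})(1-x^{6j+1})}.
$$

We do not use the Bethe ansatz. We embed the transfer matrix in the commuting family of Izergin and Korepin \cite{IK}, whose connection with this problem is described in \cite{VJS}. The eigenvalues of this family satisfy a fusion relation of the kind found in \cite{KS}. Discarding one term of such a relation is a familiar device in physics \cite{St,BP}. The work here is to prove that this term is exponentially small for {\em every} eigenvalue, and to deduce which eigenvalue dominates when the matrix is not Hermitian. The use of unitarity with the maximum principle goes back to scattering theory \cite{Cr}, and following an eigenvalue from a degenerate limit is also a step in rigorous treatments of the six-vertex model \cite{DC}.

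\section{Chromatic polynomials}\label{sec:diag}

A {\em diagram} is a plane graph drawn in a rectangle, some of whose edges end on the top or bottom side. We use the following standard representation of diagrams; see Fendley and Krushkal \cite{FK}. Suppose that $\operatorname{Re}x<0$ and put $t^2=-1/x$, so that $\sqrt q=t+1/t$. Replace each edge by two parallel strands carrying the Temperley--Lieb projection $1-e/\sqrt q$, and multiply by $q^{(d-2)/4}$ for each vertex of degree $d$. Assign $\mathbb C^2$ to each strand, and the tensor $t^{1/2}e_1\otimes e_2+t^{-1/2}e_2\otimes e_1$ to each cup and cap. A diagram with $a$ lower and $b$ upper ends then becomes a linear map $V^{\otimes a}\to V^{\otimes b}$, where $V\cong\mathbb C^3$, with these properties.
\begin{itemize}
\item It is holomorphic in $x$, is invariant under isotopy, and respects stacking, juxtaposition and deletion--contraction.
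\item A diagram with no ends has value $P(G,q)/q$, where $G$ is its dual graph.
\item If $x$ is real, then turning a diagram upside down gives the adjoint map. A single cup or cap then has norm $\sqrt{q-1}$.
\end{itemize}
Let $\cH\subseteq V^{\otimes m}$ be the span of the diagrams with $m$ upper ends and no lower ends. It is the image, under a projection, of the span of the non-crossing pairings of $2m$ strands. These pairings are linearly independent for every $t$, so $\dim\cH$ does not depend on $x$.

On two edges, let $1$ be the identity, $\dE$ a cap followed by a cup, and $\dX$ a vertex of degree four. Let $\dY:V\to V\otimes V$ be a vertex of degree three. The diagrams shaped like the letters I and H are $\dI=\dX-\dE$ and $\dH=\dX-1$. The maps
$$p_0=\dE/(q-1),\qquad p_1=\dI/(q-2),\qquad p_2=1-p_0-p_1$$
are complementary projections, and are orthogonal when $x$ is real. The Izergin--Korepin matrix $R(z)$ is given by
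\begin{align*}
zR(z)&=(z-x^2)(z-x^3)+x(z-1)(z-x^3)\dX+x^2(z-1)(z-x)\dE\\
&=(z-x^2)(1-x^3z)\,p_0+(1-x^2z)(z-x^3)\,p_1+(z-x^2)(z-x^3)\,p_2 .
\end{align*}
Put $\gamma=-x(1-x)(1-x^2)$ and $\nu(z)=(1-x^2z)(1-x^3z)$. The following facts can be read off from these two expressions.
\begin{enumerate}
\item[(a)] $R(1)=\nu(1)$, $R(x)=\gamma\dH$, $R(x^2)=\gamma\dI$ and $R(x^{-2})\dY=0$.
\item[(b)] A quarter turn of $R(z)$ is $R(x^3/z)$.
\item[(c)] $R(z)R(1/z)=\nu(z)\nu(1/z)$. If $x$ is real then $R(z)^*=R(\bar z)$, so $R(z)/\nu(z)$ is unitary for $|z|=1$.
\item[(d)] $R(z)\sim-xz\sigma$ as $z\to\infty$, and $R(z)\sim-x^4z^{-1}\sigma^{-1}$ as $z\to0$, where $\sigma=-x^{-1}-\dX-x\dE$.
\end{enumerate}
Here $\sigma$ is Yamada's crossing \cite{Ya}, the 2-cable of the Kauffman bracket crossing. An edge that passes over or under by means of $\sigma^{\pm1}$ can therefore be slid across any diagram.

We write $R_j$ for $R$ acting on edges $j$ and $j+1$, and put $\varphi(z)=(1-xz)(1-x^4/z)$. The next lemma is known, but we prove it in our normalisation.

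\begin{lemma}
For all non-zero $z$ and $w$,
\begin{align}
R_1(z)R_2(zw)R_1(w)&=R_2(w)R_1(zw)R_2(z),\label{ybe}\\
R_1(z/x)R_2(xz)(\dY\otimes1)&=\varphi(z)\,(1\otimes\dY)R(z).\label{fus}
\end{align}
\end{lemma}

\begin{proof}
All four expressions are Laurent polynomials in $z$ with exponents between $-2$ and $2$. The coefficients of $z^{\pm2}$ agree by (d), so it suffices to check three values of $z$.

In \eqref{ybe} we may take $w$ generic. The case $z=1$ is trivial, and the case $z=1/w$ is (c). When $z=x^3/w$, the middle factors are multiples of $\dE$, and the two sides are isotopic by (b).

In \eqref{fus} with $z=x$, both sides are $\nu(1)\gamma$ times the same tree. When $z=1/x$ both sides vanish, by (a). When $z=x^4$ they vanish for the same reason, after applying (b) to the two factors on the left.
\end{proof}

Let $T(z)$ be the operator on $\cH$ that encircles a diagram by a new closed edge and places $R(z)$ at each of the $m$ crossings. Thus $T(z)$ is $R_m(z)\cdots R_1(z)$ closed up with one cup and one cap. Inserting $R(w)R(w)^{-1}$ between two such closed edges, and carrying one factor round by \eqref{ybe}, shows that the $T(z)$ commute. An {\em eigenvalue} of this family will mean a joint eigenvalue $\Lambda(z)$, counted with algebraic multiplicity. These are Laurent polynomials, and their multiset varies continuously with $x$.

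Reflecting a crossing in either of its two lines exchanges $1$ and $\dE$. By (b), this has two consequences. First, if $\Lambda(z)$ is an eigenvalue then so is $\Lambda(x^3/z)$. Second, for real $x$ we have $T(z)^*=T(x^3/\bar z)$, so the family then has an orthonormal eigenbasis.

The {\em transfer matrix} of the lattice is $N=T(x)/\gamma^m$. For an end-graph $A$, let $D_A\in\cH$ be the dual of $A$ with the vertex for the distinguished face removed. We write $v=D_{C_m}$, which is a single vertex of degree $m$.

\begin{theorem}\label{thm:tm}
If $D_B'$ denotes the dual of $B$ drawn in the same way but with its ends at the bottom, then
$$P(X_{A,B}(n),q)=q\,D_B'N^{n-1}D_A .$$
\end{theorem}

\begin{proof}
The operator $N$ places $\dH$ at each crossing. In the dual graph, the closed edge adds a ring of $m$ squares and each $\dH$ adds a diagonal. So the closed diagram on the right is dual to $X_{A,B}(n)$.
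\end{proof}

\section{The dominant eigenvalue}

The function
$$
\chi(z)=\prod_{j\ge0}\frac{(1-x^{6j+2}z)(1-x^{6j+3}z)}{(1-x^{6j+5}z)(1-x^{6j+6}z)}
=\exp\Bigl(-\sum_{j\ge1}\frac{x^{2j}z^j}{j(1-x^j+x^{2j})}\Bigr)
$$
is holomorphic and non-zero for $|z|<r^{-2}$. It satisfies $\chi(z)\chi(x^3z)=\nu(z)$ and $\chi(xz)\chi(z/x)=(1-xz)\chi(z)$. Define
$$
\kappa(z)=\chi(z)\chi(x^3/z),\qquad \beta(z)=\frac{(z-x)(z-x^2)}{z\,\chi(z/x)\chi(x^2/z)} .
$$
Then $\kappa$, $\beta$ and $\varphi$ are all invariant under $z\mapsto x^3/z$, and
$$
\kappa(x)=\gamma\,g(q),\qquad \kappa(xz)\kappa(z/x)=\varphi(z)\kappa(z).
$$
If $x$ is real and $|z|=1$, then $|\kappa(z)|=|\nu(z)|$ and $|\beta(z)|=1$.

We work on the annuli
$$\cA(s)=\{z: r^{3/2+s}\le|z|\le r^{3/2-s}\}.$$
The function $\kappa$ has no zeros or poles on $\cA(5/2)$. For real $x$, the maximum principle gives $|\beta|<1$ in the interior of $\cA(3/2)$. We normalise each eigenvalue by putting
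$$F(z)=\Lambda(z)/\kappa(z)^m,$$
so that the corresponding eigenvalue of $N$ is $g(q)^mF(x)$.

\begin{lemma}\label{lem:bound}
Let $x_0\in(-1,0)$ and $\delta>0$. There is a constant $C$ such that, for all $x$ near $x_0$, all $m$, all eigenvalues and all $z\in\cA(3/2)$,
$$
|F(z)|\le Ce^{\delta m},\qquad |F(xz)F(z/x)-F(z)|\le Ce^{\delta m}|\beta(z)|^m .
$$
For real $x$ these bounds hold with $\delta=0$ and $C=9/r^3$.
\end{lemma}

\begin{proof}
Suppose first that $x$ is real. By (c), $\|T(z)\|\le(q-1)|\kappa(z)|^m$ when $|z|=1$, and $q-1\le3/r$. Applying this to $\Lambda(z)$ and $\Lambda(x^3/z)$ bounds $F$ on both boundary circles. The first inequality follows by the maximum principle.

Now put $K=R_1(z/x)R_2(xz)$, which carries a pair of edges across a third. The product $T(xz)T(z/x)$ is the closure of a string of $m$ copies of $K$. Insert $p_1+p$ on the pair of closed edges, where $p=1-p_1$. In the term containing $p_1$, we can slide $\dY$ once round the ring by \eqref{fus}. This produces a bubble of value $q-2$, so the term equals $\varphi(z)^mT(z)$.

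Equation \eqref{fus} also gives $(1\otimes p)K(p_1\otimes1)=0$. So in the other term $p$ may be repeated between consecutive copies of $K$, and
$$S(z)=T(xz)T(z/x)-\varphi(z)^mT(z)$$
is the closure of a string of $m$ copies of $\tilde K=(1\otimes p)K(p\otimes1)$. At $z=x$, the map $K$ is a multiple of $1\otimes\dI$, and so $\tilde K=0$. Hence $S$ has a zero of order at least $m$ at $z=x$.

To estimate $\tilde K$, let $\Gamma=R(x^{-2})$. This vanishes on the range of $p_1$. Its eigenvalues on the ranges of $p_0$ and $p_2$ are $(1-x^4)(1+r)$ and $(1-x^4)(r^{-2}+r^3)$, which are positive and have ratio at most $r^{-2}$. By \eqref{ybe},
$$(1\otimes\Gamma)K=R_1(xz)R_2(z/x)(\Gamma\otimes1).$$
For $|z|=1$, fact (c) therefore gives
$$K^*(1\otimes\Gamma)K=|\nu(xz)\nu(z/x)|^2(\Gamma\otimes1)=|\varphi(z)\kappa(z)|^2(\Gamma\otimes1).$$
So if the pair of edges is given the inner product $\Gamma+p_1$, then $\|\tilde K\|\le|\varphi\kappa|$. Returning to the usual inner product costs a factor $1/r$ for the whole string, and closing it costs $(q-1)^2$. Thus $\|S(z)\|\le9r^{-3}|\varphi\kappa|^m$ for $|z|=1$.

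The function $F(xz)F(z/x)-F(z)$ is an eigenvalue of $S/(\varphi\kappa)^m$. By the symmetry $z\mapsto x^3/z$, it is bounded by $9r^{-3}$ on both boundary circles, and it vanishes to order $m$ at both $x$ and $x^2$. Dividing by $\beta^m$ and using the maximum principle gives the second inequality.

Finally, let $x$ be complex and close to $x_0$, and keep the inner products used at $x_0$. By continuity, the bounds for one copy of $R$, one copy of $\tilde K$ and one factor $1/\beta$ on $|z|=1$ each worsen by a factor at most $e^{\delta/2}$. The rest of the argument is unchanged.
\end{proof}

Fix an interval $[x_1,x_2]\subset(-1,0)$ and a thin open rectangle $\cD$ containing it, which we shrink when necessary. Put $\Sigma=\cD\cup[x_1,0)$. We say that an eigenvalue is {\em regular} if $|F-1|\le1/2$ on $\cA(1)$.

\begin{lemma}\label{lem:reg}
There are $c>0$ and $m_0$ such that, for $x\in\Sigma$ and $m\ge m_0$, every regular eigenvalue satisfies $|F-1|\le e^{-cm}$ on $\cA(1)$.
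\end{lemma}

\begin{proof}
For real $x$, the maximum of $|\beta|$ on $\cA(1/2)$ is continuous in $x$, is less than 1, and is $O(r)$ as $x\to0$. So by Lemma~\ref{lem:bound},
$$\rho(z):=F(xz)F(z/x)-F(z)$$
is bounded on $\cA(1/2)$ by some $\epsilon$ that is exponentially small in $m$, uniformly on $\Sigma$.

Take principal logarithms $L=\log F$ on $\cA(1)$ and $\eta=\log(1+\rho/F)$ on $\cA(1/2)$, so that $|\eta|\le4\epsilon$. On the circle $|z|=r^{3/2}$ we have
$$L(xz)+L(z/x)-L(z)=\eta(z).$$
No multiple of $2\pi i$ appears, since each of the four terms has imaginary part at most $\pi/6$ in modulus. The Laurent coefficients therefore satisfy $(x^j+x^{-j}-1)L_j=\eta_j$.

Cauchy's estimate gives $|\eta_j|r^{3j/2}\le4\epsilon r^{|j|/2}$. Also $|x^j+x^{-j}-1|\ge\frac12r^{-|j|}$ on $\Sigma$, because $1-y+y^2\ge\frac34$ for real $y$ and $\cD$ is thin. Since $|z|^j\le r^{3j/2-|j|}$ on $\cA(1)$, we get $|L|\le16\epsilon/(1-\sqrt r)$ there.
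\end{proof}

This lemma prevents an eigenvalue from ceasing to be regular as $x$ varies, so we can count the regular eigenvalues at $q=\infty$.

\begin{lemma}\label{lem:one}
For large $m$ and every $x\in\Sigma$ there is exactly one regular eigenvalue. For fixed $m$, the angle between its eigenvector and $v$ tends to zero as $x\to0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reg}, the maximum of $|F-1|$ on $\cA(1)$ never lies in $(1/4,1/2]$. So the number of regular eigenvalues is constant on the connected set $\Sigma$. Fix $m$ and let $x\to0$ through real values. Then $g(q)\sim q\sim1/r$, and $\kappa\to1$ uniformly on $\cA(1)$.

For a non-crossing partition $\pi$ of the vertices of $C_m$, let $D_\pi$ be the diagram dual to $C_m$ with each block identified to a vertex. These diagrams span $\cH$. Use the subgraph expansion
$$P(G,q)=\sum_{Q\subseteq E(G)}(-1)^{|Q|}q^{k(Q)},$$
where $k(Q)$ is the number of components, on the edges of the old ring and the edges between the two rings. It writes $ND_\pi$ as a sum of terms $\pm q^jD_{\pi'}$, where $j$ counts the components that do not reach the new ring. We have $j<m$ unless $\pi$ consists of singletons and $Q$ is empty. So all but at most one of the eigenvalues of $N$ are $o(q^m)$, and have $F(x)\to0$.

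We next claim that $\|T(z)v-v\|=o(\|v\|)$ uniformly on $\cA(1)$. On this annulus the coefficient of $\dX$ in $R(z)$ is $(1+o(1))/q$, and the coefficients of $1$ and $\dE$ are $O(q^{-1/2})$. Expand $T(z)v$ into $3^m$ diagrams, and let $D$ be the one with $\dX$ at every crossing. Counting vertices in the dual graphs gives
$$\|v\|^2\sim q^{m-1},\qquad \langle D,v\rangle\sim q^{2m-1},\qquad\|D\|^2\sim q^{3m-1},$$
and so $\|q^{-m}D-v\|=o(\|v\|)$.

A diagram in which $d\ge1$ of the crossings are $1$ or $\dE$ has coefficient $O(q^{-m+d/2})$. Its squared norm is $P(G,q)/q$, where $G$ is formed from three $m$-cycles by making $d$ identifications between the first and second, and their mirror images between the third and second. The first $d$ identifications occur at distinct crossings, so they can close a cycle only by going all the way round the ring. They therefore remove $d$ vertices, or at least $d-1$ if $d=m$. The mirror images remove at least $d/2$ more. So $G$ has at most $3m-d-1$ vertices, and the term has squared norm $O(q^{m-2})$. This proves the claim.

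Now expand $v/\|v\|=\sum a_i\psi_i$ in the orthonormal eigenbasis. The claim says that $\sum|a_i|^2|F_i(z)-1|^2\to0$ uniformly on $\cA(1)$. So the eigenvalue with the largest $|a_i|$ is regular. Every other eigenvalue has $F_i(x)\to0$, so it is not regular and has $a_i\to0$.
\end{proof}

It remains to show that the other eigenvalues are smaller. The bound $Ce^{\delta m}$ is too weak to do this directly when $x$ is complex, so we use potential theory. We need the following standard fact \cite[Theorem 4.1.9]{Ho}. Suppose that subharmonic functions $u_k$ on a domain are locally uniformly bounded above and do not tend to $-\infty$ locally uniformly. Then a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $u$, and along it $\limsup u_k(z_k)\le u(z)$ whenever $z_k\to z$.

\begin{lemma}\label{lem:rigid}
Let $x\in(-1,0)$, and let $u$ be subharmonic in the interior of $\cA(5/2)$. Suppose that
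\begin{equation}\label{lin}
u(xz)+u(z/x)=u(z)
\end{equation}
almost everywhere on $\cA(3/2)$, and that $u(x)\ge0$. Then $u=0$ on $\cA(3/2)$.
\end{lemma}

\begin{proof}
Adding \eqref{lin} at $xz$ and at $x^2z$ gives $u(z)+u(x^3z)=0$ for $r<|z|<1/r$. Both terms are subharmonic, so both are harmonic. Thus $u$ is harmonic for $|z|>r$ and for $|z|<r^2$, and then \eqref{lin} shows that it is harmonic for $r^2<|z|<r$.

The Riesz measure of $u$ therefore lives on the circles $|z|=r$ and $|z|=r^2$. By \eqref{lin}, its part on the second circle is the image under $z\mapsto xz$ of its part on the first. On the first circle $xz=x^3/\bar z$, so the measure is invariant under the reflection $z\mapsto x^3/\bar z$.

Hence $u(z)-u(x^3/\bar z)$ is a harmonic solution of \eqref{lin}. Write it as $a+b\log|z|+\operatorname{Re}\sum_{j\ne0}c_jz^j$. Since $x^j+x^{-j}-1\ne0$ for all $j$, all the coefficients vanish.

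For $|z|=1$ we now have $u(z)=u(x^3z)=-u(z)$. So $u$ vanishes on the boundary of $\cA(3/2)$. As $u(x)\ge0$ at an interior point, the maximum principle gives $u=0$.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $x_0\in(-1,0)$. There are $c>0$ and $m_0$ such that, for $x$ near $x_0$ and $m\ge m_0$, every eigenvalue that is not regular satisfies $|F(x)|\le1-c$.
\end{lemma}

\begin{proof}
If not, there are $x_k\to x_0$, widths $m_k\to\infty$ and non-regular eigenvalues with $|F_k(x_k)|\ge1-1/k$. Put $u_k=\log|F_k|$. In statements about $u_k$, the annuli are those belonging to $x_k$, and integrals are with respect to area. Bounding each factor $R$ separately gives $u_k\le Cm_k$ on $\cA(5/2)$.

By Lemma~\ref{lem:bound}, any limit of $u_k/m_k$ is at most 0 in the interior of $\cA(3/2)$. It is also at least 0 at $x_0$, so it vanishes. Thus $\int_{\cA(s)}|u_k|=o(m_k)$ for each $s<3/2$.

Fix $s\in[1,3/2)$. By Lemma~\ref{lem:bound}, there is $c>0$ such that $|F_k(x_kz)F_k(z/x_k)-F_k(z)|\le e^{-2cm_k}$ on $\cA(s)$ for large $k$. Let $Z_k$ be the subset of $\cA(s)$ where $u_k<-cm_k$. Then
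\begin{equation}\label{approx}
u_k(x_kz)+u_k(z/x_k)-u_k(z)=O(e^{-cm_k})\qquad(z\in\cA(s)\setminus Z_k),
\end{equation}
and the area of $Z_k$ is at most $(cm_k)^{-1}\int_{\cA(s)}|u_k|$, which tends to 0.

Every point of $\cA(s+1)\setminus\cA(s)$ has the form $x_k^{\mp1}z$, where $z$ and $x_k^{\pm1}z$ both lie in $\cA(s)$. We bound $u_k$ at such a point by \eqref{approx} if $z\notin Z_k$, and by $Cm_k$ if $z\in Z_k$. This gives
\begin{equation}\label{ext}
\int_{\cA(s+1)}\max(u_k,0)\le C_s\Bigl(1+\int_{\cA(s)}|u_k|\Bigr).
\end{equation}

Let $\tilde u_k=u_k/(1+\int_{\cA(1)}|u_k|)$. By \eqref{ext} with $s=1$ and the sub-mean value inequality, these functions are locally uniformly bounded above in the interior of $\cA(2)$. So a subsequence converges there in $L^1_{\rm loc}$. We may then apply \eqref{ext} for every $s<3/2$, and obtain a subsequence that converges to a subharmonic function $u$ in the interior of $\cA(5/2)$.

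By \eqref{approx}, $u$ satisfies \eqref{lin} with $x=x_0$, and $u(x_0)\ge\limsup\tilde u_k(x_k)\ge0$. Lemma~\ref{lem:rigid} gives $u=0$ on $\cA(3/2)$, and hence $\int_{\cA(1)}|u_k|\to0$.

By \eqref{ext}, the $F_k$ are now locally bounded in the interior of $\cA(2)$. Any limit has modulus 1 on $\cA(1)$, so it is a constant $a\neq0$, and Lemma~\ref{lem:bound} gives $a^2=a$. Thus $F_k$ is regular for some large $k$, which is a contradiction.
\end{proof}

We can now confirm Baxter's formula.

\begin{theorem}\label{thm:dom}
Every compact interval $J\subset(4,\infty)$ has a connected complex neighbourhood $U$, with constants $c>0$ and $m_0$, such that the following hold for all $m\ge m_0$.
\begin{enumerate}
\item[\rm(i)] For $q\in U$, the transfer matrix $N$ has a simple eigenvalue
$$\lambda_m(q)=g(q)^m\bigl(1+O(e^{-cm})\bigr),$$
and its other eigenvalues have modulus at most $(1-c)|\lambda_m(q)|$.
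\item[\rm(ii)] For any end-graphs $A$ and $B$ of width $m$, the ratio
$$P(X_{A,B}(n),q)/\lambda_m(q)^{n-1}$$
converges locally uniformly on $U$, as $n\to\infty$, to a holomorphic function $\alpha$ that is not identically zero.
\end{enumerate}
In particular, $X_{A,B}(n)$ has a bounded number of chromatic roots in each compact subset of $U$, and $\cB_m$ does not meet $U$.
\end{theorem}

\begin{proof}
Let $[x_1,x_2]$ correspond to $J$, and let $U$ correspond to $\cD$. Part (i) follows from Lemmas~\ref{lem:reg}, \ref{lem:one} and \ref{lem:gap} and the compactness of $J$.

Let $\Pi$ be the spectral projection for the regular eigenvalue. This eigenvalue is simple, so $\Pi$ is holomorphic near each point of $\Sigma$. By Theorem~\ref{thm:tm} and (i), the limit in (ii) exists and equals $\alpha=qD_B'\Pi D_A$.

If $A$ has $a$ vertices, then $\langle D_A,v\rangle\sim q^{a-1}$ and $\|D_A\|^2\sim q^{2a-m-1}$ as $q\to\infty$. So the angle between $D_A$ and $v$ tends to zero, and the same applies to $B$. By Lemma~\ref{lem:one}, $\alpha\ne0$ for large real $q$. By analytic continuation along $\Sigma$, it is not identically zero on $U$. The last assertion follows from Hurwitz's theorem.
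\end{proof}

\section{Roots tending to four}

The function $g$ is holomorphic and non-zero on $\mathbb C\setminus[0,4]$. Roots must appear because it cannot be continued across any part of the segment.

\begin{lemma}\label{lem:nat}
If $\zeta$ is a root of unity whose order is divisible by $6$, then $|g|\to\infty$ as $x\to\zeta$ radially.
\end{lemma}

\begin{proof}
Expanding the logarithm of the product gives
$$\log|g|=-\log r+\operatorname{Re}\sum_{j\ge1}\frac{f(x^j)}{j},\qquad f(y)=\frac{y(1-y^2)}{1-y+y^2}.$$
The poles of $f$ are $\omega=e^{\pm i\pi/3}$, and $f(y)\sim\omega/(1-y/\omega)$ near each of them. Put $x=r\zeta$ and let $r\to1$. Then $(1-r)f(x^j)/j$ tends to $\omega/j^2$ if $\zeta^j$ is a pole $\omega$, and to 0 otherwise. Since $|f(y)|\le C|y|/(1-|y|)$, these terms are bounded by $C/j^2$. As $\operatorname{Re}\omega=1/2$, dominated convergence shows that $(1-r)\log|g|$ has a positive limit.
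\end{proof}

\begin{theorem}\label{thm:four}
Let $\Omega\subseteq\mathbb C$ be a connected open set that meets both $(4,\infty)$ and $[0,4]$, for example a disc centred at $4$. There are $c>0$ and $m_0$ such that, for any end-graphs $A$ and $B$ of width $m\ge m_0$ and all sufficiently large $n$, the graph $X_{A,B}(n)$ has at least $cmn$ chromatic roots in $\Omega$, counted with multiplicity.
\end{theorem}

\begin{proof}
If not, there are widths $m_k\to\infty$, end-graphs, and arbitrarily large lengths $n_k$ for which the chromatic polynomial $P_k$ has fewer than $m_kn_k/k$ roots in $\Omega$. Put
$$h_k=\frac{\log|P_k|}{m_kn_k}.$$
Choose a disc $\Delta\subset\Omega$, centred at a point of $(4,\infty)$, on which Theorem~\ref{thm:dom} applies. Take $n_k$ so large that the graph has at most $4m_kn_k$ vertices and at most $4m_kn_k$ edges, and that $h_k$ is within $1/k$ of $m_k^{-1}\log|\lambda_{m_k}|$ on $\Delta$ outside a set of area $1/k$.

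The subgraph expansion shows that the subharmonic functions $h_k$ are locally uniformly bounded above on $\mathbb C$. So a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $h$, and $h=\log|g|$ on $\Delta$. The Riesz measure of $h_k$ gives mass $1/(m_kn_k)$ to each root, so $h$ is harmonic on $\Omega$. It follows that $h=\log|g|$ on the component $\Omega_0$ of $\Omega\setminus[0,4]$ that contains $\Delta$.

Since $\Omega$ is connected, some point of $\Omega\cap[0,4]$ lies on the boundary of $\Omega_0$. Hence $\Omega_0$ contains a half-disc whose diameter lies in $(0,4)$ and whose closure lies in $\Omega$. So $g$ is bounded on this half-disc. In terms of $x$, it is bounded near an arc of the unit circle. This contradicts Lemma~\ref{lem:nat}, because the roots of unity in that lemma are dense.
\end{proof}

\begin{theorem}
The triangular lattice has $q_c=4$. Moreover, $\cB_\infty$ separates $(4,\infty)$ from $[0,4]$ in the complex plane.
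\end{theorem}

\begin{proof}
By Theorem~\ref{thm:dom}, no point of $(4,\infty)$ lies in $\cB_\infty$. By Theorem~\ref{thm:four}, the closure of every bounded connected open set meeting both $(4,\infty)$ and $[0,4]$ meets $\cB_m$ for all large $m$, and therefore meets $\cB_\infty$. Apply this to small discs about 4, and to small neighbourhoods of any path from $(4,\infty)$ to $[0,4]$.
\end{proof}

\section{Other boundary conditions}

On a cylinder, the zeros of $\alpha$ might attract a few isolated roots in $U$. On a torus there is no such factor, and the two dimensions can also grow together. We use two known results.

The first is the decomposition of Richard and Jacobsen \cite{RJ}. For $1\le\ell\le m$ and $\omega^\ell=1$, let $N_{\ell,\omega}$ be the transfer matrix on non-crossing partitions of a ring with $\ell$ marked blocks, which represent components that reach the bottom of the cylinder. Terms in which a marked block is lost, or two marked blocks merge, are discarded, and a cyclic shift of the marks has weight $\omega$. Then
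\begin{equation}\label{tor}
P(m_P\times n_P,q)=\operatorname{tr}N^n+\sum_{\ell,\omega}b_{\ell,\omega}(q)\operatorname{tr}N_{\ell,\omega}^n ,
\end{equation}
where the $b_{\ell,\omega}$ are polynomials that are bounded by $C^\ell$ on any bounded set.

These spaces are link modules for the periodic Temperley--Lieb algebra. For $\ell\ge2$ there are $2\ell$ through-strands. For $\ell=1$ the space is one of the two summands of the module with no through-strands in which non-contractible loops have weight zero. The second result \cite{MS} is that, for generic $t$, each such link module is isomorphic to a weight space of $(\mathbb C^2)^{\otimes2m}$. Diagrams act on that space as in Section~\ref{sec:diag}, except that a strand crossing a fixed vertical seam receives a diagonal twist, which is unitary for these modules.

\begin{theorem}\label{thm:torus}
Every compact interval $J\subset(4,\infty)$ has a complex neighbourhood $U$, with constants $c>0$, $m_0$ and $K$, such that
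$$P(m_P\times n_P,q)=\lambda_m(q)^n\bigl(1+O(e^{-cn})\bigr)$$
uniformly for $q\in U$, $m\ge m_0$ and $n\ge Km$. In particular, for large $m$ these tori have no chromatic roots in $U$. If $\Omega$ is as in Theorem~\ref{thm:four}, then for suitable constants they have at least $cmn$ chromatic roots in $\Omega$.
\end{theorem}

\begin{proof}
Let $T(z)$ act on the marked spaces. For generic $t$, and hence by continuity for all $t$, its eigenvalues are eigenvalues in the twisted representation. There $T(z)$ is again $R_m\cdots R_1$ closed with a cup and a cap, with an additional unitary factor. Reflection only replaces $\omega$ by $\bar\omega$. So the proofs of Lemmas~\ref{lem:bound}, \ref{lem:reg} and \ref{lem:gap} apply, with constants independent of $\ell$ and $\omega$.

As in Lemma~\ref{lem:one}, the number of regular eigenvalues in each marked space is constant on $\Sigma$. A marked block is never lost, so the entries of $N_{\ell,\omega}$ have degree at most $m-1$ in $q$. Letting $q\to\infty$ shows that this number is zero.

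Thus every eigenvalue occurring in \eqref{tor}, other than $\lambda_m$, has modulus at most $(1-c)|\lambda_m|$. There are at most $C^m$ of them, and their coefficients are at most $C^m$. The estimate follows when $K$ is large enough.

It shows that $(mn)^{-1}\log|P|\to\log|g|$ on $U$ as $m\to\infty$ with $n\ge Km$. The proof of Theorem~\ref{thm:four} now gives the last assertion.
\end{proof}

\subsection{Notes}

Graphs of maximum degree six have no chromatic roots with $|q|\ge48$, by Sokal's theorem \cite{So}. So taking $J=[4+\epsilon,48]$ in Theorem~\ref{thm:torus} shows that all sufficiently large tori with $n\ge Km$ satisfy the Birkhoff--Lewis inequality $P(G,q)>0$ for every real $q\ge4+\epsilon$. For the bare cylinder and real $q$ we have $\alpha=q\|\Pi v\|^2\ge0$. Hence for each large width, and all but finitely many $q\in J$, the chromatic polynomial is positive for all large $n$. We have not excluded these exceptional points, and we do not prove the Birkhoff--Lewis conjecture for general planar graphs.

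Nor do we determine $\cB_\infty$ away from the real axis. Baxter proposed two further eigenvalues that dominate inside the curve, and predicted from them that the Beraha numbers up to $4\cos^2(\pi/14)$ are isolated limits of roots; see also \cite{JSS,VJS}. Our estimates rest on the unitarity in (c), which is available only for $q\ge4$, and those predictions are not addressed here.

\end{document}
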